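\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem}
\newtheorem*{thmB}{Main Theorem}
\newtheorem*{corA}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\reg}{M_{\mathrm{reg}}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\title{Singular Riemannian foliations of Euclidean spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every singular Riemannian foliation of a Euclidean space, with closed leaves or not, is obtained by moving the cone over a singular Riemannian foliation of a round sphere with an abelian group of screw motions. This extends the theorem of Gromoll and Walschap to singular foliations, and reduces the Euclidean classification problem to the spherical one.
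\end{abstract}

\maketitle

\section{Introduction}

A singular Riemannian foliation decomposes a Riemannian manifold into connected submanifolds, the \emph{leaves}, which locally keep a constant distance from one another and whose dimension is allowed to jump (see Section \ref{S:prelim}). The orbits of a connected group of isometries form such a foliation, which is then called \emph{homogeneous}. One of the basic problems of the subject is to describe the singular Riemannian foliations of round spheres and of Euclidean spaces.

There are two standard sources of Euclidean examples. The first consists of the \emph{infinitesimal foliations} $(V,\F_0)$, that is, the foliations of a Euclidean vector space $V$ which have the origin as a leaf. They are the cones over the foliations of the unit sphere of $V$, and many of them are not homogeneous \cite{Rad-Clifford}. The second consists of the orbits of \emph{screw motions}: a homomorphism $\rho:\RR^k\to \mathrm{SO}(V)$ defines an isometric action of $\RR^k$ on $\RR^k\times V$ by $a\cdot(t,y)=(t+a,\rho(a)y)$. The two constructions can be combined. If each $\rho(a)$ maps leaves of $\F_0$ to leaves, then the sets
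\[
\{(t,\rho(t)y)\mid t\in \RR^k,\ y\in L_0\},\qquad L_0\in \F_0,
\]
are the leaves of a singular Riemannian foliation, which we denote by $\RR^k\times_\rho\F_0$.

For foliations without singular leaves it is known that nothing else occurs. Gromoll and Walschap \cite{GW97,GW01} showed that the fibers of a Riemannian submersion of $\RR^n$, if connected, are orbits of screw motions. A gap in their argument was closed by Speran\c{c}a and Weil \cite{SW}, and the passage from foliations to submersions is due to Florit, Goertsches, Lytchak and T\"oben \cite{FGLT}. Isoparametric foliations are also of the above form, with $\rho$ trivial \cite{Terng}.

The general singular case was taken up by Boltner \cite{Boltner}, for closed leaves. He proved that some leaf is an affine subspace, and studied the foliations induced on the normal spaces of this leaf. He constructed inhomogeneous foliations of the form $\RR^k\times_\rho\F_0$, and proved homogeneity under additional assumptions on the induced foliations. This leaves open whether the induced foliations in different normal spaces must be parallel, and whether the leaves must turn around the affine leaf at a constant rate. As far as we know, both questions have remained unanswered, even when the induced foliations are homogeneous.

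We answer them with no assumption on the foliation.

\begin{thmA}[Classification]
Every singular Riemannian foliation $\F$ of $\RR^n$ is congruent to $\RR^k\times_\rho\F_0$, for some infinitesimal foliation $(V,\F_0)$ and some homomorphism $\rho:\RR^k\to\mathrm{SO}(V)$ whose image preserves $\F_0$.
\end{thmA}

The data are essentially unique (Remark \ref{R:unique}). The foliations of spheres, which enter through $\F_0$, are not classified, and we do not address that problem. What is known about them, however, now transfers to $\RR^n$.

\begin{corA}
Let $\F=\RR^k\times_\rho\F_0$ be a singular Riemannian foliation of $\RR^n$.
\begin{enumerate}
\item $\F$ is homogeneous if and only if $\F_0$ is. In particular, every orbit-like foliation of $\RR^n$ is homogeneous.
\item If the dimensions of any two leaves differ by at most $3$, then $\F$ is homogeneous.
\end{enumerate}
\end{corA}

The Theorem will be deduced from the following rigidity statement.

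\begin{thmB}
Let $\F$ be a singular Riemannian foliation of $\RR^n$, and let $E$ be a leaf which is an affine subspace. Then every translation parallel to $E$ maps leaves of $\F$ to leaves of $\F$.
\end{thmB}

The proof rests on the idea with which Alexandrino and Radeschi proved Molino's conjecture \cite{AR17} (see also \cite{Molino,MR}). The first order approximations of the vector fields tangent to $\F$, taken along a leaf, are again tangent to $\F$, and their flows are linear isometries between the slices. Around an affine leaf this linearization is global. Hence a function which is constant along the leaves has the same integral over the unit ball of every slice. If such a function is nonnegative and tends to zero on average as one goes to infinity along $E$, it must vanish almost everywhere. We apply this principle twice. The first time, the decay comes from a universal integral bound for the second fundamental form and the O'Neill tensor of a foliation of Euclidean space. The second time, it comes from the linear growth of Jacobi fields. The classification in the regular case is not used, and is recovered by taking for $\F_0$ the foliation by points.

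\begin{example}
Let $\F_0$ be the cone over the Hopf fibration $S^{15}\to S^8$. The group $\mathrm{Spin}(9)$ permutes its leaves, so every homomorphism $\rho:\RR^k\to \mathrm{Spin}(9)$ yields an inhomogeneous foliation $\RR^k\times_\rho\F_0$ of $\RR^{k+16}$. More generally, any smooth map $g:\RR^k\to\mathrm{SO}(16)$ with $g(0)=1$ yields a smooth singular foliation, with leaves $\{(t,g(t)y)\mid t\in\RR^k,\ y\in L_0\}$, and all its slices carry Hopf fibrations. The Main Theorem shows that this foliation can be Riemannian only if these Hopf fibrations are all the same.
\end{example}

Section \ref{S:prelim} collects preliminary facts, and in Section \ref{S:class} we derive the Theorem and its Corollary from the Main Theorem. Section \ref{S:setup} draws the consequences of linearization that are needed afterwards. The integral bound is proved in Section \ref{S:estimate}. In Section \ref{S:distributions} it is used to show that two distributions associated with $\F$ are constant, and Section \ref{S:proof} completes the proof of the Main Theorem.

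\section{Preliminaries}\label{S:prelim}

A \emph{singular Riemannian foliation} $\F$ of $M=\RR^n$ is a partition into complete, connected, injectively immersed submanifolds with two properties. First, a line perpendicular to one leaf is perpendicular to all the leaves it meets. Second, the tangent spaces of the leaves are spanned by the \emph{vertical} vector fields, that is, the smooth vector fields which are everywhere tangent to the leaves. The leaves are the orbits of the vertical fields, so $\F$ is determined by its tangent spaces.

We write $L_x$ for the leaf through $x$ and $H_x=(T_xL_x)^\perp$. The vectors in $H_x$ are called \emph{horizontal}. The set
\[
\HH=\{(x,\xi)\in\RR^n\times\RR^n\mid \xi\in H_x\}
\]
is closed, since it is cut out by the equations $\langle X(x),\xi\rangle=0$ with $X$ vertical.

The leaves of maximal dimension form an open set $\reg$, whose complement is a locally finite union of submanifolds of codimension at least two. For every $x$, the vectors $\xi\in H_x$ such that $x+s\xi\in\reg$ for all small $s>0$ are dense in $H_x$. We refer to \cite[Ch.~6]{Molino} for these facts. A foliation is \emph{orbit-like} if its infinitesimal foliation at every point is closed and homogeneous \cite[Sec.~2.4]{AR17}.

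\subsection{Basic functions and the normal bundle}\label{SS:normal}

Let $\G$ be a regular Riemannian foliation of an open subset of $\RR^N$. A smooth function, defined on an open subset, is \emph{basic} if its differential vanishes on $T\G$. If $f$ and $h$ are basic, so is $\langle\nabla f,\nabla h\rangle$. For a normal vector $\xi$ at $x$, choose a basic $f$ with $\nabla f(x)=\xi$ and define
\[
B_\xi:T_x\G\to\RR^N,\qquad B_\xi\zeta=D_\zeta\nabla f .
\]
This does not depend on $f$, because a basic gradient which vanishes at $x$ vanishes along the plaque of $x$. We write $B_\xi=B_\xi^\top+B_\xi^\perp$ for the tangential and normal parts. Up to sign, $B_\xi^\top$ is the shape operator, hence symmetric, and $B_\xi^\perp$ is the adjoint of the O'Neill tensor.

Let $\omega=\sum d\xi_i\wedge dx_i$ be the symplectic form of $\RR^N\times\RR^N=T^*\RR^N$, and regard the normal bundle $\nu\G$ as a submanifold of this space.

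\begin{lemma}\label{L:kernel}
The kernel of $\omega|_{\nu\G}$ at $(x,\xi)$ is $\{(\zeta,B_\xi\zeta)\mid \zeta\in T_x\G\}$.
\end{lemma}

\begin{proof}
Take coordinates $(a,b)$ in which the plaques are the level sets of $b$, with dual coordinates $(p,q)$. Then $\nu\G=\{p=0\}$ and $\omega|_{\nu\G}=\sum dq_j\wedge db_j$. The kernel is tangent to the sets on which $b$ and $q$ are constant. These are the graphs, over the plaques, of the differentials of the basic functions $\sum q_jb_j$.
\end{proof}

\subsection{Mean curvature and analyticity}

The next fact is known \cite{GW09,AR15}. We include a proof, to make clear that the leaves need not be closed. It uses the equifocality theorem of Alexandrino and T\"oben \cite{AT}: if $\xi$ is a basic normal field along a regular plaque, then the map $x\mapsto x+\xi(x)$ has constant rank on the plaque.

\begin{proposition}\label{P:laplace}
Let $\F$ be a singular Riemannian foliation of $\RR^n$. If $f$ is a basic function on an open subset of $\reg$, then $\Delta f$ is basic.
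\end{proposition}

\begin{proof}
Put $\xi=\nabla f$ and $B=B_\xi$. The trace of $\Hess f$ over $H_x$ is the Laplacian of $f$ in the local quotient, so it suffices to show that $\tr B^\top$ is constant along a plaque. At each point $x$ of the plaque consider the polynomials
\[
p(s)=\det(I+sB^\top),\qquad q(s)=\det\big((I+sB)^*(I+sB)\big).
\]
For small $s$, the map $I+sB$ sends $T_xL_x$ onto the tangent space $T'$ of the leaf through $x+s\xi$. Thus $p^2/q$ is the squared determinant of the orthogonal projection $T'\to T_xL_x$. This equals the squared determinant of the orthogonal projection $H_x\to H_{x+s\xi}$, which is the differential at $s\xi$ of the exponential map of the local quotient. Therefore the rational function $p^2/q$ does not depend on $x$.

Let $s_0\neq0$ be real and $N=\ker(I+s_0B)$. The symmetric operator $(I+sB)^*(I+sB)=(I+sB^\top)^2+s^2(B^\perp)^*B^\perp$ acts on $N$ as $(1-s/s_0)^2$, and for $s=s_0$ it is positive definite on $N^\perp$. So $q$ vanishes at $s_0$ to order $2\dim N$, which does not depend on $x$ by equifocality. Hence the real zeros of $p$, with their multiplicities, do not depend on $x$. Since $p$ has only real zeros and $p(0)=1$, neither does $p'(0)=\tr B^\top$.
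\end{proof}

\begin{corollary}\label{C:analytic}
A singular Riemannian foliation of $\RR^n$ is real analytic on $\reg$. Two such foliations which have the same tangent spaces on a nonempty open set are equal.
\end{corollary}

\begin{proof}
By Proposition \ref{P:laplace}, $\Delta$ induces on each local quotient a second order elliptic operator with smooth coefficients and no term of order zero. Such an operator has local solutions with any prescribed differential at a given point \cite[Part II, \S5.4]{BJS}. So the regular plaques are the level sets of submersions with harmonic, hence analytic, components.

Let $\F$ and $\F'$ agree on an open set. The set $\reg\cap\reg'$ is connected, so by analyticity they have the same tangent spaces on all of it. An $\F$-vertical field $X$ is then tangent to $\F'$ on $\reg'$, by continuity. Let $x$ be any point, and let $\xi\in H'_x$ be such that $x+s\xi\in\reg'$ for small $s>0$. Then $\langle X(x+s\xi),\xi\rangle=0$, and in the limit $X(x)\perp\xi$. Such vectors $\xi$ are dense in $H'_x$, so $X$ is $\F'$-vertical. By symmetry, $\F=\F'$.
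\end{proof}

\subsection{The affine leaf}

We use three known results.
\begin{itemize}
\item The leaf closures of a singular Riemannian foliation of a complete manifold form a singular Riemannian foliation \cite{AR17}.
\item A singular Riemannian foliation of $\RR^n$ with closed leaves has a leaf which is an affine subspace \cite{Boltner}.
\item A regular Riemannian foliation of a complete contractible manifold has a closed leaf \cite{FGLT}.
\end{itemize}

\begin{proposition}\label{P:affine}
Every singular Riemannian foliation $\F$ of $\RR^n$ has a leaf which is an affine subspace.
\end{proposition}

\begin{proof}
By the first two results, some leaf closure $E$ is an affine subspace. Every leaf contained in $E$ is dense in $E$. Since the dimension of the leaves is lower semicontinuous, $\F|_E$ is a regular Riemannian foliation. By the third result one of its leaves is closed, and so equals $E$.
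\end{proof}

\subsection{Linearization along the affine leaf}\label{SS:lin}

Let $E$ be an affine leaf of $\F$, of dimension $k$. We write $\RR^n=\RR^k\times V$, with $E=\RR^k\times\{0\}$ identified with $\RR^k$. Points are denoted by $x=(t,y)$, and the \emph{slices} are the subspaces $V_t=\{t\}\times V$.

The Homothetic Transformation Lemma (\cite[Ch.~6]{Molino}, \cite[Sec.~2.2]{AR17}) says that the homotheties around a plaque preserve the foliation, in any tube on which the normal exponential map is a diffeomorphism. For $E$ the radius of the tube is arbitrary. Thus
\[
h_\lambda(t,y)=(t,\lambda y)
\]
maps leaves to leaves for every $\lambda>0$. The next proposition is the linearization procedure of \cite{Molino,MR,AR17} in our situation.

\begin{proposition}\label{P:lin}
There are smooth maps $A_1,\dots,A_k:E\to\so(V)$ such that the vector fields $Y_i(t,y)=(e_i,A_i(t)y)$ are vertical. In particular, for every $t\in E$ there is $g(t)\in\mathrm{SO}(V)$ such that $(0,y)$ and $(t,g(t)y)$ lie in the same leaf for all $y\in V$.
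\end{proposition}

\begin{proof}
Using a partition of unity, extend the constant field $e_i$ on $E$ to a vertical field $X=(a,c)$. The fields $h_\lambda^*X=(a(t,\lambda y),\lambda^{-1}c(t,\lambda y))$ are vertical. As $\lambda\to0$ they converge pointwise to $Y_i=(e_i,A_i(t)y)$, where $A_i(t)=\partial_yc(t,0)$. So $Y_i$ is vertical. The line $s\mapsto(t,sy)$ is perpendicular to $E$, hence $(0,y)\in H_{(t,y)}$ and $\langle A_i(t)y,y\rangle=0$. Finally, let $g(t)$ be the restriction to $V_0$ of the time one flow of $\sum t_iY_i$, with the $t_i$ held constant.
\end{proof}

The homotheties also allow us to move along the two components of a horizontal vector separately.

\begin{proposition}\label{P:shear}
If $(w,v)$ is horizontal at $(t,y)$, then it is horizontal at $(t+sw,y)$ and at $(t,y+sv)$, for every $s\in\RR$.
\end{proposition}

\begin{proof}
Applying $h_\lambda$, we see that $(w,v/\lambda)$ is horizontal at $(t,\lambda y)$, and therefore at $(t+sw,\lambda y+sv/\lambda)$. Applying $h_\lambda^{-1}$, we see that $(w,v)$ is horizontal at $(t+sw,y+s\lambda^{-2}v)$. Since $\HH$ is closed, the first claim follows by letting $\lambda\to\infty$. For the second, replace $s$ by $\lambda^2s$ and let $\lambda\to0$.
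\end{proof}

By Proposition \ref{P:lin} the leaves are transverse to the slices, and
\begin{equation}\label{E:tangent}
T_xL_x=\operatorname{span}\{Y_1(x),\dots,Y_k(x)\}\oplus (T_xL_x\cap V).
\end{equation}
Let $\F_t$ be the partition of $V_t\cong V$ into the components of its intersections with the leaves. It is spanned by the vertical fields $X-\sum\langle X,e_i\rangle Y_i$, with $X$ vertical. A vector $v$ is normal to $\F_t$ at $y$ if and only if $(w,v)\in H_{(t,y)}$ for some $w$, namely $w_i=-\langle A_i(t)y,v\rangle$. By Proposition \ref{P:shear}, $\F_t$ is a singular Riemannian foliation of $V$. It is the infinitesimal foliation of $\F$ at $(t,0)$.

\section{The classification, assuming the Main Theorem}\label{S:class}

We first check that $\RR^k\times_\rho\F_0$ is a singular Riemannian foliation. It is the image of the product foliation under the diffeomorphism $(t,y)\mapsto(t,\rho(t)y)$, which is bi-Lipschitz on bounded sets. So it is spanned by vertical fields and has complete leaves. Its tangent space at $(t,y)$ is spanned by the tangent space of $\F_0$ at $y$ and by the Killing fields $(e_i,d\rho(e_i)y)$. A line which is perpendicular to either of these at one point remains so at all of its points.

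Given an infinitesimal foliation $(V,\F_0)$, let $N\subset\mathrm{O}(V)$ be the group of isometries which map leaves to leaves. It is compact, being the stabilizer of the closed set of horizontal vectors. Its Lie algebra $\mathfrak n$ contains the ideal
\[
\mathfrak z=\{D\in\so(V)\mid y\mapsto Dy \text{ is vertical for }\F_0\}.
\]
The orthogonal complement $\mathfrak z^\perp$ of $\mathfrak z$ in $\mathfrak n$, for the trace form, is an ideal as well.

\begin{proof}[Proof of the Theorem]
Let $E$ be an affine leaf (Proposition \ref{P:affine}), and use the notation of Section \ref{SS:lin}. By the Main Theorem, the tangent space of $\F$ at $(t,y)$ does not depend on $t$. Hence $\F_t=\F_0$ for all $t$, and the fields $(e_i,A_i(0)y)$ are vertical. Their flows preserve $\F$ and permute the slices, so $A_i(0)\in\mathfrak n$. Let $C_i$ be the component of $A_i(0)$ in $\mathfrak z^\perp$. The fields $Z_i=(e_i,C_iy)$ are still vertical, and so are their brackets. This gives $[C_i,C_j]\in\mathfrak z\cap\mathfrak z^\perp=0$, and therefore $\rho(t)=\exp(\sum t_iC_i)$ is a homomorphism into $N$. By \eqref{E:tangent}, the foliations $\F$ and $\RR^k\times_\rho\F_0$ have the same tangent spaces, so they are equal.
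\end{proof}

\begin{remark}\label{R:unique}
Once $E$ is chosen, $\F$ determines $\F_0$ and the homomorphism $\RR^k\to\mathfrak n/\mathfrak z$ induced by $d\rho$, and is determined by them. The choice of $E$ does not matter. Indeed, another affine leaf has dimension at least $k$ and constant distance from $E$, so it is $\RR^k\times\{y_0\}$, where $\{y_0\}$ is a leaf of $\F_0$ fixed by $\rho$. The translation by $y_0$ is a composition of homotheties centered at $0$ and $y_0$, so it preserves $\F_0$, and hence $\F$. Thus the congruence classes of singular Riemannian foliations of $\RR^n$ correspond to the pairs consisting of an infinitesimal foliation of $\RR^{n-k}$ and a Lie algebra homomorphism $\RR^k\to\mathfrak n/\mathfrak z$, up to $\mathrm O(k)\times\mathrm O(n-k)$, for $0\le k\le n$.
\end{remark}

\begin{proof}[Proof of the Corollary]
A foliation is homogeneous if and only if it is spanned by vertical Killing fields. If $\F_0$ is homogeneous, then $\F$ is spanned by the $Z_i$ and the fields $(0,Dy)$, $D\in\mathfrak z$. Conversely, a vertical Killing field of $\F$ is tangent to $E$, so it has the form $(a+Ct,Dy)$. If these fields span $\F$, then those with $a=0$ span $\F_0$ along $V_0$. This proves (1). Under the assumption of (2), the leaves of $\F_0$ have dimension at most $3$. Singular Riemannian foliations of round spheres of dimension at most $3$ are homogeneous \cite{Rad-low}, so (1) applies.
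\end{proof}

\section{The setup}\label{S:setup}

From now on $\F$ is a singular Riemannian foliation of $\RR^n=E\times V$ with $E$ as a leaf. A superscript $E$ or $V$ on $\nabla$, $\Delta$ or $\Hess$ means that derivatives are taken only in $t$, or only in $y$. Our aim is to show that $\nabla^Ef$ is constant along the plaques, for every basic function $f$. Linearization enters through the next two propositions.

\begin{proposition}\label{P:stationary}
Let $\varphi:\RR^n\to[0,\infty]$ be a Borel function which is constant on each leaf, and let $r>0$. Then $\int_{|y|\le r}\varphi(t,y)\,dy$ does not depend on $t$.
\end{proposition}

\begin{proof}
By Proposition \ref{P:lin} we have $\varphi(t,g(t)y)=\varphi(0,y)$, with $g(t)$ orthogonal.
\end{proof}

\begin{proposition}\label{P:basic}
If $f,h_1,h_2$ are basic functions on an open subset of $\reg$, then so are
\[
b(h_1,h_2):=\langle\nabla^Eh_1,\nabla^Eh_2\rangle,\qquad \Delta^Ef,\qquad \Hess^Ef(\nabla^Eh_1,\nabla^Eh_2),\qquad |\Hess^Ef|^2 .
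\]
\end{proposition}

\begin{proof}
The restriction of a basic function to $V_t$ is basic for $\F_t$. So $\langle\nabla^Vh_1,\nabla^Vh_2\rangle$ is constant along the plaques of $\F_t$. The same holds for $\Delta^Vf$, by Proposition \ref{P:laplace} applied to $\F_t$. Both functions are also annihilated by the $Y_i$, since the local flows of the $Y_i$ preserve $f,h_1,h_2$ and are isometries between slices. By \eqref{E:tangent}, both are basic. Subtracting them from the basic functions $\langle\nabla h_1,\nabla h_2\rangle$ and $\Delta f$ gives the first two claims. The other two follow from the identities
\begin{align*}
2\Hess^Ef(\nabla^Eh_1,\nabla^Eh_2)&=b(b(f,h_1),h_2)+b(b(f,h_2),h_1)-b(b(h_1,h_2),f),\\
|\Hess^Ef|^2&=\tfrac12\Delta^Eb(f,f)-b(f,\Delta^Ef).\qedhere
\end{align*}
\end{proof}

\section{An integral estimate}\label{S:estimate}

The estimate of this section will be applied to the intersections of the leaves with the subspaces $E\times\{y\}$. We have no control on the singularities of these intersections, so we state it for foliations defined almost everywhere. It is in the spirit of the integral formulas for the horizontal geodesic flow on compact manifolds, with the polynomial growth of $\RR^k$ in place of compactness. Norms of linear maps are Hilbert--Schmidt norms.

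\begin{proposition}\label{P:estimate}
Let $\Omega\subset\RR^k$ be an open set whose complement has measure zero, and let $\G$ be a regular Riemannian foliation of $\Omega$, of codimension $m$. Assume that a line which is perpendicular to $\G$ at one point of $\Omega$ is perpendicular to $\G$ at all of its points in $\Omega$. Then for all $R>0$
\[
\int_{\Omega\cap\{|t|\le R\}}\Big(\sum_{a=1}^m|B_{w_a}|^2\Big)^{1/2}dt\ \le\ C\,R^{k-1},
\]
where $w_1,\dots,w_m$ is an orthonormal basis of $\nu_t\G$ and $C$ depends only on $k$.
\end{proposition}

\begin{proof}
We may assume $0<m<k$. Put $l=k-m$. Below, $c$ and $C$ denote positive constants depending only on $k$. For $(t,w)\in\nu\G$ and an orthonormal basis $\tau_1,\dots,\tau_l$ of $T_t\G$, define the polynomial with values in $\Lambda^l\RR^k$
\[
Q_w(s)=(\tau_1+sB_w\tau_1)\wedge\dots\wedge(\tau_l+sB_w\tau_l)=Q_0+sQ_1+s^2Q_2+\cdots .
\]

\emph{Step 1: the Jacobian of the geodesic flow.} The linear symplectic map $\Phi_s(t,w)=(t+sw,w)$ sends the open set $\{(t,w)\in\nu\G\mid t+sw\in\Omega\}$ injectively into $\nu\G$. We claim that its Jacobian, for the measure $dw\,dt$ on $\nu\G$, is $|Q_w(s)|$.

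Consider the $(k+m)$-form $\Theta=\frac1{m!}\,\omega^m\wedge\theta$ on $\RR^k\times\RR^k$, where $\theta$ is the $\Lambda^l\RR^k$-valued $l$-form which assigns to $l$ vectors the wedge product of their $t$-components. The tangent space of $\nu\G$ at $(t,w)$ has a basis of the form
\[
(\tau_j,B_w\tau_j),\qquad (w_a,*),\qquad (0,w_a),\qquad\quad 1\le j\le l,\quad 1\le a\le m,
\]
which has volume one for $dw\,dt$. By Lemma \ref{L:kernel} the first $l$ vectors lie in the kernel of $\omega|_{\nu\G}$, and $\omega^m/m!$ takes the value $\pm1$ on the remaining $2m$. So $\Theta$ takes the value $\pm Q_0$ on this basis, and $|\Theta|=dw\,dt$ on $\nu\G$. Since $\Phi_s^*\omega=\omega$, the form $\Phi_s^*\Theta$ takes the value $\pm Q_w(s)$ on the same basis. This proves the claim.

\emph{Step 2: an upper bound.} For fixed $(t,w)$, the differential of $(t,w)\mapsto t+sw$ on $\nu\G$ is surjective for $s=0$, and hence for all but finitely many $s$. So the map $\nu\G\times\RR\to\RR^k$, $(t,w,s)\mapsto t+sw$, is a submersion almost everywhere. It follows that $t+sw\in\Omega$ for almost all $(t,w,s)$. Let $D_R=\{(t,w)\in\nu\G\mid |t|\le R,\ |w|\le1\}$. For almost every $s\in[0,R]$, the map $\Phi_s$ sends almost all of $D_R$ into $D_{2R}$. By Step 1,
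\begin{equation}\label{E:upper}
\int_{D_R}\Big(\frac1R\int_0^R|Q_w(s)|\,ds\Big)\,dw\,dt\ \le\ \operatorname{vol}(D_{2R})\ \le\ CR^k .
\end{equation}

\emph{Step 3: a lower bound.} We have $|Q_0|=1$ and
\[
|Q_1|^2=(\tr B_w^\top)^2+|B_w^\perp|^2,\qquad 2\langle Q_2,Q_0\rangle=(\tr B_w^\top)^2-|B_w^\top|^2,
\]
where the second equality uses that $B_w^\top$ is symmetric. Hence $|B_w|^2\le|Q_1|^2+2|Q_2|$. All norms on the space of polynomials of degree at most $k$ are equivalent. Applying this to $s\mapsto Q_w(Rs)$, and using $1+R^2|Q_2|\ge2R|Q_2|^{1/2}$, we obtain
\[
\frac1R\int_0^R|Q_w(s)|\,ds\ \ge\ c\,\big(1+R|Q_1|+R^2|Q_2|\big)\ \ge\ c\,R\,|B_w| .
\]
Together with \eqref{E:upper} this gives $\int_{D_R}|B_w|\,dw\,dt\le CR^{k-1}$. Since $B_w$ is linear in $w$, the integral of $|B_w|$ over $|w|\le1$ is at least $c(\sum_a|B_{w_a}|^2)^{1/2}$.
\end{proof}

\section{Two distributions}\label{S:distributions}

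For $x\in\reg$, let $P_x:H_x\to E$ be the orthogonal projection. Its adjoint sends $\tau\in E$ to the horizontal part $(\tau,0)^H$ of $(\tau,0)$. Thus $E$ is the orthogonal sum of
\[
W_x=P_x(H_x)=\{\nabla^Ef(x)\mid f\text{ basic}\}\qquad\text{and}\qquad K_x=\{\tau\in E\mid(\tau,0)\in T_xL_x\}.
\]
Let $m$ be the maximum of $\dim W_x$ on $\reg$, and let $U\subset\reg$ be the open set where it is attained. Since $\F$ is analytic on the connected set $\reg$, the complement of $U$ in $\RR^n$ has measure zero. If $m=0$, then $\nabla^Ef=0$ for all basic $f$, and Propositions \ref{P:constant} and \ref{P:gradient} below are trivial. We therefore assume $m>0$ in their proofs.

By Proposition \ref{P:basic}, the singular values of $P_x$ are constant along the regular leaves. So $U$ is a union of leaves. For $x\in U$, let $\sigma(x)\in(0,1]$ be the smallest nonzero singular value of $P_x$, and put $\sigma=0$ outside $U$. Then $\sigma$ is constant on each leaf, and
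\begin{equation}\label{E:sigma}
|(\tau,0)^H|\ \ge\ \sigma(x)\,|\mathrm{pr}_{W_x}\tau|\qquad\text{for all }x\in U,\ \tau\in E.
\end{equation}

\begin{proposition}\label{P:constant}
There is a subspace $W\subset E$ such that $W_x=W$ for all $x\in U$.
\end{proposition}

\begin{proof}
\emph{Step 1: $W_{(t,y)}$ is locally constant in $t$.} For $y\in V$ put $\Omega_y=\{t\mid(t,y)\in U\}$. The restriction to $\Omega_y\times\{y\}$ of a local submersion defining $\F$ has constant rank $m$. So $K$ is tangent to a regular foliation $\G_y$ of $\Omega_y$, with normal distribution $W$, and the functions $f(\cdot,y)$ are basic for $\G_y$ when $f$ is basic for $\F$. By Proposition \ref{P:shear}, a line perpendicular to $\G_y$ at one point is so at all of its points in $\Omega_y$. In particular $\G_y$ is Riemannian. By Fubini's theorem, it satisfies the assumptions of Proposition \ref{P:estimate} for almost every $y$.

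Let $B$ denote the tensor of $\G_y$. For $x=(t,y)\in U$, choose basic functions $f_1,\dots,f_m$ such that the vectors $w_a=\nabla^Ef_a$ are orthonormal at $x$. By Proposition \ref{P:basic}, they are orthonormal along the whole plaque of $\F$ through $x$. On this plaque define $\beta\ge0$ by
\[
\beta^2=\sum_a\big(|B_{w_a}^\top|^2+2|B_{w_a}^\perp|^2\big)=\sum_a|\Hess^Ef_a|^2-\sum_{a,i,j}\Hess^Ef_a(w_i,w_j)^2 .
\]
The first expression shows that $\beta$ is a well defined continuous function on $U$. The second shows, by Proposition \ref{P:basic}, that it is constant on the leaves of $\F$. Extend it by zero to $\RR^n$.

Fix $r>0$. By Proposition \ref{P:stationary}, $I=\int_{|y|\le r}\beta(t,y)\,dy$ does not depend on $t$. Integrating Proposition \ref{P:estimate} over $|y|\le r$ gives
\[
I\cdot\operatorname{vol}\{|t|\le R\}=\int_{|y|\le r}\int_{|t|\le R}\beta\,dt\,dy\ \le\ C'R^{k-1},
\]
with $C'$ independent of $R$. Letting $R\to\infty$ we get $I=0$. Hence $\beta=0$ on $U$. This means that $\Hess^Ef(\tau,\cdot)=0$ for all $\tau\in K$ and all basic $f$. Thus every $t$-derivative of $\nabla^Ef$ lies in $W$, which proves the claim.

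\emph{Step 2: the leaves contain lines.} Let $x=(t,y)\in U$ and $\tau\in K_x$. By Step 1, the line $s\mapsto(t+s\tau,y)$ is tangent to $\F$ as long as it stays in $U$, and hence it runs in $L_x$ during that time. Since $L_x$ is complete and contained in $U$, the whole line lies in $L_x$. By Step 1 again, $K$ and $W$ are constant along it.

\emph{Step 3: $K_{(t,y)}$ is locally constant in $y$.} Let $(t,y(r))$ be a smooth curve in $U$, and let $\tau(r)\in K_{(t,y(r))}$ depend smoothly on $r$. Primes denote derivatives at $r=0$. By Step 2, each line $c_r(s)=(t+s\tau(r),y(r))$ lies in a regular leaf. So the variation field $J(s)=(s\tau',y')$ along $c_0$ has a locally constant projection to the local quotients. Therefore $|J(s)^H|=|J(0)^H|\le|y'|$. Now $\sigma$ and $W$ are constant along $c_0$, and \eqref{E:sigma} at the point $c_0(s)$ gives
\[
|s|\,\sigma\,|\mathrm{pr}_W\tau'|\ \le\ |(s\tau',0)^H|\ \le\ 2|y'|\qquad\text{for all }s\in\RR .
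\]
Hence $\tau'\in K$, which proves the claim.

By Steps 1 and 3, $K_x$ equals a fixed subspace $K$ on some open subset of $U$. By analyticity, the constant fields $(\tau,0)$ with $\tau\in K$ are tangent to $\F$ on all of $\reg$. Comparing dimensions, $K_x=K$ for every $x\in U$.
\end{proof}

\section{Translations along the affine leaf}\label{S:proof}

We now know that the vectors $\nabla^Ef$ stay in the fixed subspace $W$, and that their inner products are constant along the plaques. It remains to rule out that they rotate inside $W$.

\begin{proposition}\label{P:gradient}
For every basic function $f$ on an open subset of $\reg$, the functions $\partial f/\partial t_i$ are basic.
\end{proposition}

\begin{proof}
Here $B$ denotes the tensor of $\F$ on $\reg$. For $\zeta\in T_xL_x$ and $\xi=\nabla f(x)$ we have $D_\zeta\nabla^Ef=\mathrm{pr}_E(B_\xi\zeta)$. So we must show that the analytic tensor $\mathrm{pr}_E\circ B$ vanishes. As $\reg$ is connected, it is enough to show that its zero set $Z$ has positive measure.

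Let $x=(t,y)\in U$ and $\zeta\in T_xL_x$. The vector $D_\zeta\nabla^Ef$ lies in $W$, by Proposition \ref{P:constant}. It vanishes if $\nabla^Ef(x)=0$, because $b(f,f)$ is basic. So there is a linear map
\[
S_\zeta:W\to W,\qquad S_\zeta(\nabla^Ef(x))=D_\zeta\nabla^Ef ,
\]
and $x\in Z$ if and only if $S_\zeta=0$ for all $\zeta$. We claim that
\begin{equation}\label{E:decay}
\sigma(t+w,y)\,|S_\zeta w|\ \le\ |\zeta|\qquad\text{for all }w\in W .
\end{equation}
This is trivial if $x'=(t+w,y)\notin U$, so let $x'\in U$. Choose $v$ such that $\xi=(w,v)\in H_x$. The linear map
\[
\Psi(t,y,w,v)=(t+w,y,w,v)
\]
of $\RR^n\times\RR^n$ is symplectic, and it preserves $\HH$ by Proposition \ref{P:shear}. Hence it maps a neighbourhood of $(x,\xi)$ in the normal bundle of $\F|_{\reg}$ onto a neighbourhood of $(x',\xi)$ in the same bundle, and it preserves the kernel of $\omega$ there. By Lemma \ref{L:kernel}, the vector $(\zeta,B_\xi\zeta)$ lies in this kernel. The first component of its image is $\zeta+(S_\zeta w,0)$, and by the same lemma this vector is tangent to the leaf through $x'$. Taking horizontal parts at $x'$ gives $|(S_\zeta w,0)^H|\le|\zeta|$, and \eqref{E:decay} follows from \eqref{E:sigma}.

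Fix $t\in E$, and suppose that $(t,y)\notin Z$ for almost every $y$. Proposition \ref{P:stationary}, applied to the characteristic function of the null set $\RR^n\setminus U$, shows that $(t,y)\in U$ for almost every $y$. Thus for almost every $y$ there is a vector $\zeta$ at $(t,y)$ with $S_\zeta\ne0$. By \eqref{E:decay},
\[
\lim_{T\to\infty}\sigma(t+Tw,y)=0\qquad\text{for all }w\in W\setminus\ker S_\zeta .
\]
Since $0\le\sigma\le1$, dominated convergence gives
\[
\lim_{T\to\infty}\int_{w\in W,\ |w|\le1}\ \int_{|y|\le1}\sigma(t+Tw,y)\,dy\,dw=0 .
\]
But by Proposition \ref{P:stationary} the inner integral equals $\int_{|y|\le1}\sigma(t,y)\,dy>0$, whatever $T$ and $w$ are. This contradiction shows that $Z$ meets every slice in a set of positive measure. By Fubini's theorem, $Z$ has positive measure.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $X$ be a vertical field and $f$ a basic function on an open subset of $\reg$. By Proposition \ref{P:gradient},
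\[
[\partial_{t_i},X]f=-X(\partial_{t_i}f)=0 .
\]
So the local flows of the fields $\partial_{t_i}$ preserve the regular foliation $\F|_{\reg}$. Fix a ball whose closure lies in $\reg$. For every small $a\in E$, the foliation $\F$ and its translate by $a$ have the same tangent spaces on this ball, and by Corollary \ref{C:analytic} they are equal. The translations along $E$ which preserve $\F$ thus form a group containing a neighbourhood of $0$, and this group is all of $E$.
\end{proof}

\end{document}
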